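\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{corintro}[theointro]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bk}{\mathbf k}
\newcommand{\bH}{\mathbf H}
\newcommand{\bA}{\mathbf A}
\newcommand{\sN}{\mathsf N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\trop}{\operatorname{trop}}
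\newcommand{\cl}{\operatorname{cl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\GL}{\mathrm{GL}}

\title[Approximation by tropical cycles]{Approximation of strongly positive Lagerberg currents by tropical cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Lagerberg current on a smooth projective tropical toric variety, or on an open subset of $\R^n$, is a weak limit of effective tropical cycles if and only if it is closed and strongly positive. On a tropical abelian variety, the only further condition is that its class is a real combination of Hodge classes. So the tropical analogue of Demailly's Hodge conjecture for positive currents holds on these spaces in every codimension, although the complex conjecture fails on toric varieties. As applications, we determine the closure of the complex tropical currents and the pseudoeffective cones of tropical abelian varieties.
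\end{abstract}

\keywords{Lagerberg currents, tropical cycles, toric varieties, tropical abelian varieties, Hodge conjecture for positive currents}
\subjclass{Primary 14T10; Secondary 32U40, 14C30, 14M25}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $N$ be a lattice of rank $n$ with dual $M$. A smooth fan $\Sigma$ in $N_\R$ determines a complex toric variety $X_\Sigma$ and its tropicalization $N_\Sigma$, which is a partial compactification of $N_\R$. The space $N_\Sigma$ carries the bigraded algebra of Lagerberg forms, with differentials $d'$ and $d''$, and the dual spaces of Lagerberg currents \cite{Lag,BGJK}. As in complex geometry, there are weakly positive, positive and strongly positive currents. Burgos Gil, Gubler, Jell and K\"unnemann \cite[Theorem B]{BGJK} proved that the direct image $\trop_*$ identifies the closed positive Lagerberg currents with the closed positive currents on $X_\Sigma^{\rm an}$ which are invariant under the compact torus $\mathbb S$ and under a natural involution $F$.

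The basic examples of closed positive Lagerberg currents are the \emph{effective tropical cycles}, that is, balanced polyhedral complexes with rational slopes and non-negative real weights. They are strongly positive. It is natural to ask whether there are, up to weak limits, any other closed strongly positive currents.

In complex geometry, this is Demailly's Hodge conjecture for positive currents \cite{Dem82}. It predicts that a closed strongly positive current on a projective manifold is a limit of effective cycles as soon as its class is a real combination of Hodge classes. Demailly proved it in codimension one and showed that it implies the Hodge conjecture. Babaee and Huh \cite{BH} disproved it on a smooth projective toric fourfold, and Adiprasito and Babaee \cite{AB} gave toric counterexamples whenever dimension and codimension are at least two. Our main result is that the tropical statement is true.

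\begin{theointro}\label{thmA}
Let $X$ be either $N_\Sigma$ for a smooth projective fan $\Sigma$, or an arbitrary open subset of $N_\R$. Let $p+q=n$. A Lagerberg current of bidegree $(q,q)$ on $X$ is the weak limit of a sequence of effective tropical cycles of dimension $p$ if and only if it is closed and strongly positive.
\end{theointro}

On $N_\Sigma$, our cycles are finite complexes and may have components in the boundary strata. On open subsets of $N_\R$, they are locally finite. For $2\le p\le n-2$ there are constant positive forms which are not strongly positive \cite[\S 2.2]{BGJK}, so strong positivity cannot be relaxed to positivity.

The Hodge condition is invisible on toric varieties, but it appears on a \emph{tropical abelian variety}. This is a real torus $X=N_\R/\Pi$ for which there is a positive definite form $Q$ with $Q(\Pi,\cdot)\subset M$. Its tropical cohomology $H^{q,q}(X)$ is the space of constant $(q,q)$-forms. We denote by $\Hdg^q(X)$ the $\Q$-vector space of rational classes killed by the eigenwave operator of Mikhalkin and Zharkov \cite{MZ}, and by $\Hdg^q(X)_\R$ its real span (see Subsection \ref{ss:abelian}).

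\begin{theointro}\label{thmB}
A Lagerberg current of bidegree $(q,q)$ on a tropical abelian variety $X$ is the weak limit of a sequence of effective tropical cycles if and only if it is closed and strongly positive and its class lies in $\Hdg^q(X)_\R$.
\end{theointro}

In both theorems, the approximating cycles can be chosen to be \emph{locally sums of complete intersections}: near every point of the stratum in which it lies, each component is a non-negative combination of stable intersections of effective tropical hypersurfaces. The theorems have the following consequences.

\begin{corintro}\label{corC}
On a tropical abelian variety $X$, the closure of the cone of classes of effective cycles of codimension $q$ is the cone of strongly positive forms in $\Hdg^q(X)_\R$. Every class of $\Hdg^q(X)$ in the interior of this cone is the class of an effective cycle with rational weights. In particular, $\Hdg^q(X)$ is spanned by classes of tropical cycles.
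\end{corintro}

\begin{corintro}\label{corD}
Let $\Sigma$ be smooth and projective. A current $S$ on $X_\Sigma^{\rm an}$ is a weak limit of complex tropical currents of effective cycles if and only if $S$ is closed, positive, invariant under $\mathbb S$ and $F$, and $\trop_*S$ is strongly positive.
\end{corintro}

We now relate these results to earlier work. A closed positive $(1,1)$-current on $N_\R$ is $d'd''$ of a convex function \cite{Lag}. So in codimension one, Theorem \ref{thmA} is essentially the approximation of convex functions by piecewise affine ones; see \cite{Bab} for the link with complex hypersurfaces. We know of no earlier result for $2\le p\le n-2$. The complex tropical currents in Corollary \ref{corD} are those of \cite{Bab,BH}. The last sentence of Corollary \ref{corC} is the tropical Hodge conjecture for abelian varieties. That conjecture was proved in codimension one by Jell, Rau and Shaw \cite{JRS}, and for rationally triangulable smooth projective tropical varieties by Amini and Piquerez \cite{AP}. Kontsevich proposed to look for a counterexample among tropical Weil classes, see \cite{Zha,Bro}. The point of Theorem \ref{thmB} is that it controls both the sign of the weights and the position of the cycles.

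Let us describe the proof. After regularization, the current $T$ is a smooth form in the interior of the strongly positive cone. We write $T$ locally as a polynomial in Hessians $d'd''f$ and replace each function $f$ by a piecewise affine one. This yields cycles converging to $T$, but in general with a negative part of large mass. Two observations remove it.

First, fix convex reference functions $g_i$. Pointwise, $T$ is a polynomial $A$ in the forms $d'd''g_i$ whose coefficients are non-negative functions. We show that every such $A$ comes from a presentation of $T$ by Hessians, each Hessian being expanded in terms of the $d'd''g_i$. The reason is that the relations among Hessians are generated by $(d'\ell\wedge d''\ell)^2=0$, and that this relation can be realized with an arbitrary coefficient $c(x)$ by means of the function $c(x)(\ell(y)-\ell(x))^4$.

Second, if $d'd''f=\sum a_i\,d'd''g_i$ with variable coefficients $a_i$, then $f$ and the $g_i$ have piecewise affine approximations satisfying this relation up to a small convex function. The errors form a soft sheaf, so the local approximations can be glued. The resulting cycle is the polynomial $A$ evaluated on effective hypersurfaces, up to an error which is dominated by an effective cycle of small mass.

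The closest precedent for the first observation is Petrunin's approximation of Riemannian manifolds by polyhedral spaces \cite{Pet}. His cone of non-negative cosectional curvature is the cone of strongly positive $(2,2)$-forms, and he uses, following Gromov, the freedom to vary the $\Sym^4$-component of $\Sym^2\Sym^2$. The second observation rests on a variant of Richberg's maximum construction \cite{Ric}. Related results are the density theorem of Ambrosio, Brena and Conti for piecewise affine functions \cite{ABC}, and Knoerr's description of smooth valuations as signed sums of mixed volumes \cite{Kno}. Our regularization on open sets adapts the kernel method of Dinh and Sibony \cite{DS}.

The paper is organized as follows. Section \ref{s:pos} collects linear algebra and facts about currents. In Section \ref{s:symbols}, we construct the presentations by Hessians. Section \ref{s:approx} proves the approximation theorem for smooth forms, on every polarized integral affine manifold and on the sphere. Section \ref{s:open} treats open subsets of $N_\R$ and abelian varieties, and Section \ref{s:toric} treats toric varieties. We do not treat non-projective fans, or tropical manifolds with matroidal singularities.

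\section*{Notation and conventions}

We follow \cite{BGJK} for Lagerberg forms and currents, and we identify $N$ with $\Z^n$ when convenient. Throughout, $p+q=n$. If $q=0$, a closed current is a locally constant function. If $p=0$, a positive current is a measure and hence a limit of discrete measures. Theorems \ref{thmA} and \ref{thmB} are clear in these cases, so we assume $1\le q\le n-1$. Convex means locally convex. Tensor products of sheaves are taken over $\Q$.

\section{Strong positivity and tropical cycles}\label{s:pos}

\subsection{Linear algebra}
Let $E$ be a real vector space of dimension $n$. We write $\Lambda^{a,b}=\Lambda^aE\otimes\Lambda^bE$ for the graded pieces of the exterior algebra of $E\oplus E$, and $d'v$, $d''v$ for the two copies of $v\in E$. Put $[v]=d'v\wedge d''v$. Let $W^q$ be the linear span of the products $[v_1]\wedge\dots\wedge[v_q]$, and let $W^q_+$ be the convex cone which they generate. This is the closed cone of strongly positive forms. We have $W^1=\Sym^2E$.

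If $\theta\in W^1$ is positive definite, then $\theta^q$ dominates a positive multiple of each generator, so it lies in the interior of $W^q_+$ in $W^q$.

Let $\sN\colon\Lambda^{a,b}\to\Lambda^{a+1,b-1}$ be the derivation with $\sN(d''v)=d'v$ and $\sN(d'v)=0$.

\begin{lem}\label{lem:linalg}
For $0\le k\le n$, the following hold.
\begin{enumerate}[(i)]
\item The map $\sN$ is injective on $\Lambda^{k-1,k}$. Its kernel on $\Lambda^{k,k}$ is $W^k$, and $\Lambda^{k,k}=W^k\oplus\sN\Lambda^{k-1,k+1}$.
\item The kernel of the multiplication map $\Sym^kW^1\to W^k$ is spanned by the monomials $[v]\cdot[v]\cdot[v_3]\cdots[v_k]$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The operator $\sN$ is the raising operator for the action of $\mathfrak{sl}_2$ on $\Lambda(E\otimes\R^2)$, and $\Lambda^{a,b}$ has weight $a-b$. This gives the injectivity and the decomposition with $\ker\sN$ in place of $W^k$. By the dual Cauchy formula \cite[Exercise 6.11]{FH}, the kernel of $\sN$ on $\Lambda^{k,k}$ is an irreducible $\GL(E)$-module. It contains the non-zero submodule $W^k$, so the two agree.

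(ii) Let $B$ be the quotient of $\Sym^kW^1$ by these monomials. Choose a basis $(v_i)$ of $E$ and put $x_{ij}=v_iv_j\in\Sym^2E$. Polarizing the relation $[v]^2=0$ gives
\[
x_{ia}x_{ib}=-\tfrac12x_{ii}x_{ab},\qquad x_{ii}x_{ia}=0 .
\]
So a monomial vanishes in $B$ if some index occurs three times, and we may extract a factor $x_{ii}$ for each index $i$ occurring twice. The highest weights of $B$ therefore have the form $(2^a,1^b)$. The corresponding weight space is spanned by the products of $x_{11}\cdots x_{aa}$ with a monomial that pairs off the next $b$ indices.

A highest weight vector is alternating in these $b$ indices. If $b>0$, each of the spanning monomials is fixed by a transposition, so there is no such vector. Hence the only highest weight is $(2^k)$, and it occurs at most once. Since $B$ maps onto $W^k\neq0$, it is isomorphic to $W^k$.
\end{proof}

\subsection{Currents and cycles}\label{ss:currents}
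Let $U\subset\R^n$ be open and put $\beta=d'd''|x|^2/2$. A current $T$ on $U$ is strongly positive if and only if it is a measure with values in $W^q_+$. We then write $T\ge0$. The measure $T\wedge\beta^p$ controls all its coefficients. The weak topology on such currents is metrizable, which we use in diagonal arguments.

If $T\ge0$ is closed and $f$ is convex, then $d'd''f\wedge T=d'd''(fT)$ is closed and strongly positive. This product is continuous under locally uniform convergence of $f$ and weak convergence of $T$. The iterated product $d'd''f_1\wedge\dots\wedge d'd''f_q$ is symmetric and multilinear \cite[\S2]{Lag}, so it extends to functions which are locally differences of convex ones.

A \emph{tropical cycle} is a current which is locally the current of integration over a balanced polyhedral complex with rational slopes and real weights. It is closed, and it is strongly positive precisely when it is effective \cite[\S3]{Gub}. If $u_1,\dots,u_q$ are piecewise affine with rational slopes, then $d'd''u_1\wedge\dots\wedge d'd''u_q$ is the tropical cycle obtained by taking iterated corner loci. This is the tropical Poincar\'e--Lelong formula \cite[\S3]{GK}.

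We write $Z\succeq0$ if, near each point, $Z$ is a non-negative combination of such products with all $u_k$ convex. Such a cycle is effective, and it is locally a sum of complete intersections. Here we may also allow factors which are convex \emph{real} linear combinations of piecewise affine functions with rational slopes. Indeed, the convex conewise linear functions on a rational fan form a rational polyhedral cone.

If $v_k$ and $e_k$ are such real combinations and the functions $v_k\pm e_k$ are convex, then
\begin{equation}\label{eq:dom}
\bigwedge_{k}d'd''v_k\pm\bigwedge_kd'd''e_k=2^{1-q}\sum_{\epsilon_1\cdots\epsilon_q=\pm1}\ \bigwedge_kd'd''(v_k+\epsilon_ke_k)\succeq0,
\end{equation}
where the $\epsilon_k$ are signs.

\section{Presentations of closed forms by Hessians}\label{s:symbols}

\subsection{Affine manifolds and the sphere}
In Sections \ref{s:symbols} and \ref{s:approx}, $X$ is one of the following $n$-dimensional manifolds. It comes with two local systems of functions $H\subset H_\R$.
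\begin{enumerate}[(a)]
\item $X$ is a second countable manifold with transition maps in $\GL_n(\Z)\ltimes\R^n$. Here $H_\R$ consists of the affine functions, and $H$ of those with rational slope.
\item $X$ is the unit sphere in $\R^{n+1}$. Here $H_\R$ consists of the linear forms, and $H$ of the rational ones.
\end{enumerate}
Case (b) will serve to compactify $N_\R$.

In case (a), a \emph{chart} is an integral affine chart, and we put $h_0=1$. In case (b), a chart is a hemisphere $\{h_0>0\}$ with $h_0=\pm x_i$, with the coordinates $x_j/h_0$ for $j\ne i$. In a chart, we always read a function $f$ as $f/h_0$. Then $H_\R$ becomes the space of affine functions.

A function is \emph{convex} if it is so in the charts. This is consistent: in case (b), it means that the $1$-homogeneous extension is convex. Let $\PL$ be the sheaf of functions obtained locally from $H$ by finitely many maxima and $\Q$-linear combinations. Such a function is locally a difference of convex $\PL$ functions.

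Let $\bH$ be the flat bundle of rank $n+1$ defined by $H_\R$. Let $E\subset\bH$ be the kernel of evaluation at the base point; it is isomorphic to the cotangent bundle. The $a$-forms with values in $\Lambda^b\bH$ form a bigraded algebra $\bA^{a,b}$ with the de Rham differential $d$. Let $\iota$ be the contraction with the evaluation map. It is an odd derivation, and its kernel is the subalgebra $A^{a,b}$ of forms with values in $\Lambda^bE$.

In a chart, $A^{\cdot,\cdot}$ is the algebra of Lagerberg forms, where $d''x_i$ is the section $z\mapsto x_i-x_i(z)$ of $\bH$. Differentiating this section gives, in the chart,
\begin{equation}\label{eq:d}
d\alpha=d'\alpha+\mathbf 1\wedge\sN\alpha\qquad(\alpha\in A^{\cdot,\cdot}),
\end{equation}
where $\mathbf 1$ is the constant function. So $\iota d$ is a globally defined algebraic operator on $A^{\cdot,\cdot}$. It equals $\sN$ up to the positive factor $h_0$, and we denote it by $\sN$ as well. A section $T$ of $W^q$ satisfies $dT=0$ if and only if it is a closed Lagerberg form in the charts. It then has a de Rham class
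\[
\cl(T)\in H^q(X,\Lambda^qH_\R).
\]

For a smooth function $f$, let $jf\in\bA^{0,1}$ assign to $z$ the element of $H_\R$ tangent to $f$ at $z$. Then $\iota(jf)=f$, and $\theta(f):=d(jf)$ is $d'd''f$ in the charts.

\begin{defi}
A closed section $T$ of $W^q$ is \emph{admissible} if $\cl(T)$ lies in the image of $H^q(X,\R\otimes\Lambda^q_\Q H)$. A \emph{polarization} is a global section $g$ of $C^\infty/H$ such that $\theta(g)$ is positive definite.
\end{defi}

\subsection{Symbols}
For a sheaf $\mathcal G$ of $\Q$-vector spaces containing $H$, put
\[
S^q(\mathcal G)=\R\otimes(\mathcal G/H)^{\otimes q}.
\]
We call its sections \emph{symbols}. A section $s$ of $S^q(C^\infty)$ is locally a finite sum $\sum c_j\,f_{j1}\otimes\dots\otimes f_{jq}$. It defines a closed section
\[
\theta(s)=\sum c_j\,\theta(f_{j1})\wedge\dots\wedge\theta(f_{jq})
\]
of $W^q$. For a section $s$ of $S^q(\PL)$, the same formula defines a tropical cycle $\theta(s)$ in each chart. In case (a), these glue to a cycle on $X$.

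The next lemma is an instance of the Bernstein--Gelfand--Gelfand construction \cite{CSS}. We give a direct proof.

\begin{lem}\label{lem:exact}
Let $T=d\sigma$ be a section of $W^q$, where $\sigma\in\bA^{q-1,q}(X)$. Then $T=\theta(s)$ for a global section $s$ of $S^q(C^\infty)$. In case (a), we have $T=d'd''S$, where $S$ is the $W^{q-1}$-component of $\iota\sigma$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:linalg}(i), we have $\iota\sigma=S+\sN\tau$ with $S$ a section of $W^{q-1}$ and $\tau\in A^{q-2,q}(X)$. Using a partition of unity and Hessians of quadratic functions, write $S$ as a locally finite sum
\[
S=\sum_jf_j\,\theta(f_{j2})\wedge\dots\wedge\theta(f_{jq}),
\]
where $f_j$ has compact support in a chart on which the $f_{jk}$ are defined. Put
\[
s=\sum_jf_j\otimes f_{j2}\otimes\dots\otimes f_{jq},\qquad \sigma'=\sum_j(jf_j)\wedge\theta(f_{j2})\wedge\dots\wedge\theta(f_{jq}).
\]
Then $\iota\sigma'=S$ and $d\sigma'=\theta(s)$. The form $r=\sigma-\sigma'-d\tau$ satisfies $\iota r=0$, so it lies in $A^{q-1,q}$. Since $dr=T-\theta(s)$ lies in $A^{q,q}$, we get $\sN r=\iota dr=0$. Hence $r=0$ by Lemma \ref{lem:linalg}(i), and $T=\theta(s)$. In case (a), we have $\theta(s)=d'd''S$.
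\end{proof}

\begin{prop}\label{prop:symbol}
If $T$ is admissible, then $T=\theta(s)$ for a global section $s$ of $S^q(C^\infty)$.
\end{prop}

\begin{proof}
The map $H^{\otimes q}\to\Lambda^q_\Q H$ splits. So $\cl(T)$ is represented by the image $\bar c$ of a \v Cech $q$-cocycle $c$ with values in $\R\otimes H^{\otimes q}$, on a locally finite cover $(V_\alpha)$. Let $(\chi_\alpha)$ be a subordinate partition of unity and put $P_\alpha(h)=\chi_\alpha h$ for $h\in H$. On $V_\alpha$, consider the symbol
\begin{equation}\label{eq:cech}
s_\alpha=\sum_{\gamma_1,\dots,\gamma_q}(P_{\gamma_1}\otimes\dots\otimes P_{\gamma_q})\,c_{\alpha\gamma_1\dots\gamma_q},
\end{equation}
where each term is extended by zero. By the cocycle relation, $c_{\alpha'\gamma_1\dots\gamma_q}-c_{\alpha\gamma_1\dots\gamma_q}$ is a sum of $q$ terms, the $k$-th of which does not depend on $\gamma_k$. Since $\sum_\gamma P_\gamma(h)=h$ is zero in $C^\infty/H$, we get $s_\alpha=s_{\alpha'}$ on overlaps. So the $s_\alpha$ define a global symbol $s$.

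For $t\in[0,1]$, put $P^t_\gamma(h)=(1-t)\chi_\gamma\otimes h+t\,j(\chi_\gamma h)\in\bA^{0,1}$. Again $\sum_\gamma P^t_\gamma(h)$ is the flat section $h$. So if we replace $P_{\gamma_1}\otimes\dots\otimes P_{\gamma_q}$ in \eqref{eq:cech} by $dP^t_{\gamma_1}\wedge\dots\wedge dP^t_{\gamma_q}$, we obtain a closed form on $X\times[0,1]$ with values in $\Lambda^q\bH$.

At $t=1$ this form is $\theta(s)$. At $t=0$ it is $\pm\sum d\chi_{\gamma_1}\wedge\dots\wedge d\chi_{\gamma_q}\otimes\bar c_{\alpha\gamma_1\dots\gamma_q}$, which is the de Rham representative of $\bar c$ up to a universal sign \cite[\S9]{BT}. Hence one of the forms $T\pm\theta(s)$ is exact, and we conclude by Lemma \ref{lem:exact}.
\end{proof}

\subsection{Labels}
A \emph{reference system} is a locally finite cover $(X_i)_{i\in I}$ of $X$ by relatively compact open subsets of charts, together with functions $g_i$ on $X_i$ which are positive definite quadratic forms in these charts. Repetitions among the $X_i$ are allowed. Put $I(x)=\{i\mid x\in X_i\}$. We require that the forms $\theta(g_i)(x)$ with $i\in I(x)$ span $W^1$ at every point $x$.

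Let $\cL$ be the $C^\infty$-module of expressions $a=\sum a_i\xi_i$, where the $\xi_i$ are variables and $a_i$ is a smooth function with support in $X_i$. Its stalk at $x$ is free on the $\xi_i$ with $i\in I(x)$. Its symmetric power $\Sym^q\cL$ over $C^\infty$ consists of polynomials in the $\xi_i$. The substitution $\xi_i\mapsto\theta(g_i)$ defines a map $\mu\colon\Sym^q\cL\to W^q$. Using a partition of unity, we fix a $C^\infty$-linear right inverse $\lambda\colon W^1\to\cL$ of $\mu$.

\begin{defi}
The sheaf of \emph{labelled functions} is
\[
\cE=\{(f,a)\in C^\infty\oplus\cL\mid\theta(f)=\mu(a)\}.
\]
It contains $H$ as the pairs $(h,0)$. Multiplying the second components gives the \emph{label} $a(s)\in\Sym^q\cL$ of a section $s$ of $S^q(\cE)$. We put $\theta(s)=\mu(a(s))$.
\end{defi}

\begin{lem}\label{lem:poslabel}
Let $T$ be a smooth form with values in the interior of $W^q_+$. Then there are a reference system and a global section $A$ of $\Sym^q\cL$ with non-negative coefficients such that $\mu(A)=T$.
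\end{lem}

\begin{proof}
Fix $x$. The products of $q$ positive definite forms generate a dense convex subcone of $W^q_+$, and this subcone contains the interior of $W^q_+$. So there are finitely many positive definite forms $Q_i$ spanning $W^1$ whose products generate a cone with $T(x)$ in its interior. Subtracting a small multiple of $(\sum Q_i)^q$, we see that $T(x)$ is a polynomial in the $Q_i$ all of whose coefficients are positive.

Choose quadratic forms $g_i$ in a chart with $\theta(g_i)(x)=Q_i$. The products of the $\theta(g_i)$ span $W^q$ near $x$. Hence $T$ is, near $x$, a polynomial in the $\theta(g_i)$ with smooth positive coefficients. Now combine these local expressions by a locally finite partition of unity, using separate variables for each member of the cover.
\end{proof}

The following proposition is the first observation from the introduction.

\begin{prop}\label{prop:label}
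Let $T=\theta(s_0)$ for a global section $s_0$ of $S^q(C^\infty)$. Then every global section $A$ of $\Sym^q\cL$ with $\mu(A)=T$ is the label of a global section of $S^q(\cE)$.
\end{prop}

\begin{proof}
The map $f\mapsto\hat f=(f,\lambda\theta(f))$ lifts $s_0$ to $S^q(\cE)$. Subtracting the label of this lift, we may assume $\mu(A)=0$.

We have $\cL=\ker\mu\oplus\lambda(W^1)$. By Lemma \ref{lem:linalg}(ii), near any point $A$ is a finite sum of terms
\[
\kappa\cdot b_2\cdots b_q\qquad\text{and}\qquad c\cdot\lambda[\ell]\cdot\lambda[\ell]\cdot b_3\cdots b_q .
\]
Here $\kappa$ is a section of $\ker\mu\subset\cL$, $c$ is a smooth function, $\ell$ is a linear form in a chart, and each $b_k$ lies in $\ker\mu$ or equals $\lambda[\ell_k]$ for a linear form $\ell_k$. By a partition of unity, it suffices to realize each such term, for compactly supported $\kappa$ or $c$, by a symbol supported in $\supp\kappa$ or $\supp c$.

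Each $b_k$ is the label of a section $e_k$ of $\cE$, namely of $(0,b_k)$ or of $\widehat{\ell_k^2/2}$. A term of the first kind is the label of $(0,\kappa)\otimes e_2\otimes\dots\otimes e_q$. For the second kind, take the Hessian of $c(x)(\ell(y)-\ell(x))^4$ in $y$, then the Hessian in $x$, and put $x=y$. This gives the identity
\[
\sum_{m=0}^4(-1)^m\binom4m\,\theta(c\ell^m)\otimes\theta(\ell^{4-m})=24\,c\,[\ell]\otimes[\ell]
\]
in the bundle $W^1\otimes_\R W^1$. So the term is the label of
\[
\frac1{24}\sum_{m=0}^4(-1)^m\binom4m\,\widehat{c\ell^m}\otimes\widehat{\ell^{4-m}}\otimes e_3\otimes\dots\otimes e_q.\qedhere
\]
\end{proof}

\section{Approximation of smooth forms}\label{s:approx}

\subsection{Piecewise affine approximation of labelled functions}
Fix a reference system. For each $i$, choose convex $\PL$ functions $g_i^k$ on $X_i$ which converge uniformly to $g_i$ as $k\to\infty$.

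We consider families $u=(u_\bk)$ of $\PL$ functions indexed by $\bk=(k_i)\in\N^I$. Multi-indices are needed only because $X$ may be non-compact. Put $|\bk|_x=\min_{i\in I(x)}k_i$. Limits \emph{at $x$} are taken as $|\bk|_x\to\infty$. For $z$ near $x$ we have $I(z)\supset I(x)$, so a limit at $x$ is also a limit at $z$.

A \emph{null family at $x$} is a family of $\PL$ functions on a neighbourhood $V$ of $x$ which are convex for large $|\bk|_x$ and tend to $0$ uniformly on $V$ as $|\bk|_x\to\infty$.

\begin{defi}\label{def:approx}
A family $u$ \emph{approximates} the labelled function $(f,a)$ at $x$ if there are a neighbourhood $V$ of $x$ and a null family $w$ at $x$, defined on $V$, such that:
\begin{enumerate}[(i)]
\item $u_\bk\to f$ uniformly on $V$ as $|\bk|_x\to\infty$;
\item if $|\bk|_x$ is large, then for every $z\in V$ the two functions
\[
w_\bk\pm\Bigl(u_\bk-\sum_ia_i(z)\,g_i^{k_i}\Bigr)
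\]
are convex in a neighbourhood of $z$.
\end{enumerate}
\end{defi}

This is an open condition on $x$. Let $\cF$ be the sheaf of triples $(u,f,a)$ such that $u$ approximates $(f,a)$ at every point. It is a sheaf of $\Q$-vector spaces, and it contains $H$ as the constant families. The next lemma is the second observation from the introduction.

\begin{lem}\label{lem:richberg}
The morphism of sheaves $\cF\to\cE$ is surjective.
\end{lem}

\begin{proof}
Let $(f,a)$ be a labelled function near $x$. In a chart, choose a closed ball $B$ of radius $2\rho$ around $x$ such that $B\subset X_i$ for $i\in I(x)$ and $a_i|_B=0$ for all other $i$. Let $V$ be the concentric open ball of radius $\rho$. From now on, $i$ runs through $I(x)$. Choose $\kappa>0$ with $\sum\Hess g_i\ge4\kappa\,\mathrm{Id}$ on $B$, and put $\Gamma_\bk=\sum g_i^{k_i}$.

Fix $\delta>0$. Choose $0<r<\rho$ such that $|a_i(z)-a_i(y)|\le\delta/2$ for all $y,z\in B$ with $|z-y|\le r$. For $y\in B$, let
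\[
p_y=h_y+\sum_i(a_i(y)-\delta)\,g_i,
\]
where the affine function $h_y$ is chosen so that $p_y$ is tangent to $f$ at $y$. Since $\Hess f=\sum a_i\Hess g_i$, the Hessian of $f-p_y$ is at least $2\delta\kappa\,\mathrm{Id}$ within distance $r$ of $y$. So we have there
\[
f(z)-p_y(z)\ge\delta\kappa\,|z-y|^2 .
\]
Put $\gamma=\delta\kappa r^2/16$. Choose a finite set $Y\subset B$ such that every $z\in V$ admits $y\in Y$ with $|z-y|<r/2$ and $f(z)-p_y(z)<\gamma$.

For $y\in Y$, choose $\tilde h_y\in H$ close to $h_y$, and rational numbers $b_{yi}$ close to $a_i(y)-\delta$ with $b_{yi}\ge a_i(y)-3\delta/2$. We can arrange that, for large $|\bk|_x$, the $\PL$ functions $\tilde p_y=\tilde h_y+\sum b_{yi}g_i^{k_i}$ satisfy $|\tilde p_y-p_y|<\gamma$ on $B$. Define
\[
u_\bk(z)=\max\{\tilde p_y(z)\mid y\in Y,\ |z-y|<r\}\qquad(z\in V).
\]
Then $f-2\gamma<u_\bk<f+\gamma$. A term with $r/2\le|z-y|<r$ is less than $f(z)-3\gamma$, so it does not attain the maximum. Hence, near a given point $z$, the function $u_\bk$ is the maximum of the $\tilde p_y$ over the fixed set $\{y\in Y\mid|z-y|<r\}$. In particular $u_\bk$ is $\PL$. For these $y$ we have $b_{yi}\ge a_i(z)-2\delta$, and therefore
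\begin{equation}\label{eq:lower}
u_\bk-\sum_ia_i(z)g_i^{k_i}+2\delta\,\Gamma_\bk\quad\text{is convex near }z .
\end{equation}

Now let $\delta=\delta_\bk$ be rational and tend to $0$ so slowly that the construction applies for large $|\bk|_x$. For the remaining $\bk$, put $u_\bk=0$. Then $u_\bk\to f$ uniformly on $V$. Let $u'$ be the family obtained in the same way from $(-f,-a)$, with the same $\delta_\bk$. Adding \eqref{eq:lower} for $u$ and for $u'$ shows that $u_\bk+u'_\bk+4\delta_\bk\Gamma_\bk$ is convex. So $w_\bk=u_\bk+u'_\bk+6\delta_\bk\Gamma_\bk$ is a null family. Condition (ii) of Definition \ref{def:approx} follows from \eqref{eq:lower} for $u$ if the sign is $+$, and from \eqref{eq:lower} for $u'$ if the sign is $-$.
\end{proof}

\begin{lem}\label{lem:soft}
Every global section of $S^q(\cE)$ lifts to a global section of $S^q(\cF)$.
\end{lem}

\begin{proof}
Let $\cK$ be the kernel of $\cF\to\cE$. Its sections are the families which are differences of two null families at every point. They are stable under maxima and minima, because
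\[
\max(w_1-w_2,\,w_3-w_4)=\max(w_1+w_4,\,w_3+w_2)-(w_2+w_4).
\]

We claim that $\cK$ is c-soft. Let $u$ be a section near a compact set $K$. Choose finitely many points $x_m\in K$, neighbourhoods $V_m$ of $x_m$, and $\PL$ functions $\psi_m\ge0$ with compact support in $V_m$, with the following properties. The sets $\{\psi_m>1\}$ cover $K$. We have $I(z)\supset I(x_m)$ for $z\in V_m$. Finally, $u_\bk\to0$ uniformly on $V_m$ as $|\bk|_{x_m}\to\infty$.

Choose rational numbers $\eta_{m,\bk}\ge\sup_{\supp\psi_m}|u_\bk|$ which tend to $0$ as $|\bk|_{x_m}\to\infty$. Then $\Psi_\bk=\sum_m\eta_{m,\bk}\psi_m$ is a global section of $\cK$. The family $\max(-\Psi,\min(u,\Psi))$, extended by zero, is a global section which agrees with $u$ near $K$. This proves the claim.

On a manifold, the tensor product of a flat c-soft sheaf with any sheaf is c-soft \cite[Lemma 3.1.2]{KS}, and c-soft sheaves are acyclic \cite[\S2.5]{KS}. By Lemma \ref{lem:richberg}, the sequence $0\to\cK\to\cF/H\to\cE/H\to0$ is exact. Hence
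\[
\Gamma(X,(\cF/H)\otimes\mathcal G)\longrightarrow\Gamma(X,(\cE/H)\otimes\mathcal G)
\]
is surjective for every sheaf $\mathcal G$ of $\Q$-vector spaces. Apply this to the $q$ factors in turn.
\end{proof}

A global section $s$ of $S^q(\cF)$ has a label $a(s)$ and a smooth form $\theta(s)$, through its image in $S^q(\cE)$. For each $\bk$, it also gives a global section $s_\bk$ of $S^q(\PL)$.

\begin{prop}\label{prop:almost}
Suppose that $a(s)$ has non-negative coefficients. Then every point $x$ has a neighbourhood $V$ and a null family $w$ on $V$ such that, in any chart containing $x$,
\[
\theta(s_\bk)\longrightarrow\theta(s)\quad\text{and}\quad\theta(s_\bk)+(d'd''w_\bk)^q\succeq0
\]
on $V$, as $|\bk|_x\to\infty$ and for large $|\bk|_x$ respectively.
\end{prop}

\begin{proof}
On a small neighbourhood $V$, write $s=\sum_jc_j\bigotimes_l(u^{jl},f^{jl},a^{jl})$. We may assume that only indices in $I(x)$ occur, and that one null family $w'$ works in Definition \ref{def:approx} for all the factors. Choose an integer $C$ bounding all $|a_i^{jl}|$ on $V$, and put
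\[
v_\bk=w'_\bk+C\sum_{i\in I(x)}g_i^{k_i}.
\]
The functions $v_\bk$ and $u_\bk^{jl}+v_\bk$ are convex and converge uniformly. The first assertion follows from the continuity of products.

Fix $z\in V$ and write $u^{jl}_\bk=p^{jl}+e^{jl}$ with $p^{jl}=\sum_ia_i^{jl}(z)g_i^{k_i}$. Near $z$, the functions $w'_\bk\pm e^{jl}$, $v_\bk\pm e^{jl}$ and $v_\bk\pm p^{jl}$ are convex. We expand $\theta(s_\bk)$. The terms without a factor $e^{jl}$ add up to the polynomial $a(s)(z)$ evaluated at the hypersurfaces $d'd''g_i^{k_i}$. This sum is $\succeq0$ by our assumption. To each remaining term we apply \eqref{eq:dom}, and we get
\[
\theta(s_\bk)+C'\,d'd''w'_\bk\wedge(d'd''v_\bk)^{q-1}\succeq0
\]
near $z$. The integer $C'$ does not depend on $z$ or $\bk$, so this holds on $V$. Now take $w_\bk=\varepsilon_\bk v_\bk+C'\varepsilon_\bk^{1-q}w'_\bk$, with positive rational numbers $\varepsilon_\bk$ tending to $0$ so slowly that $\varepsilon_\bk^{1-q}w'_\bk\to0$.
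\end{proof}

\subsection{The approximation theorem for smooth forms}
It remains to absorb the local errors $(d'd''w_\bk)^q$ in one global effective cycle. This is where the polarization is used.

\begin{thm}\label{thm:smooth}
Suppose that $X$ has a polarization. Let $T$ be a smooth closed strongly positive $(q,q)$-form on $X$ which is admissible. Then there are global sections $s_m$ of $S^q(\PL)$ such that, in every chart, $\theta(s_m)\succeq0$ and $\theta(s_m)\to T$ weakly.
\end{thm}

\begin{proof}
Let $g$ be a polarization. By Proposition \ref{prop:symbol}, we have $T=\theta(s_0)$. Replacing $s_0$ by $s_0+\varepsilon g^{\otimes q}$ and using a diagonal argument, we may assume that $T$ has values in the interior of $W^q_+$. By Lemma \ref{lem:poslabel}, Proposition \ref{prop:label} and Lemma \ref{lem:soft}, there is a global section $s$ of $S^q(\cF)$ with $\theta(s)=T$ whose label has non-negative coefficients.

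We call $G=g+\psi$, with $\psi$ a continuous function on $X$, a \emph{convex $\PL$ potential} if it is convex and $\PL$ for the local representatives of $g$. It then defines a global section of $\PL/H$.

Given a point $x$, take a small closed ball $B$ around $x$, a representative of $g$ near $B$, and an element $h\in H$ slightly above the tangent function of $g$ at $x$. Since $g$ is strictly convex, we can arrange that for some $c>0$ and some neighbourhood $V'\subset B$ of $x$ we have
\begin{equation}\label{eq:cap}
h-g\ge3c\ \text{ on }V',\qquad h-g\le-3c\ \text{ on }\partial B .
\end{equation}
Moreover $\sup_B(h-g)$ can be made arbitrarily small. Take a locally finite family of such balls for which the sets $V'$ cover $X$, and let $\psi(z)$ be the maximum of $(h-g)(z)$ over the balls containing $z$. By \eqref{eq:cap}, $g+\psi$ is a convex $\PL$ potential. So there are convex $\PL$ potentials $G$ with $|G-g|$ smaller than any prescribed positive continuous function.

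Now fix another locally finite family $(x_l,B_l,V'_l,h_l,c_l)$ as in \eqref{eq:cap}, with the $V'_l$ covering $X$. We require $h_l-g\le1/2$ on $B_l$, and that $B_l$ lies in the neighbourhood which Proposition \ref{prop:almost} provides at $x_l$. Let $w^l$ be the corresponding null family. Choose a convex $\PL$ potential $G$ with $|G-g|\le c_l$ on $B_l$ for all $l$.

Given $m\ge1$, choose positive rational numbers $t_l$ with $\sum t_l\le1/m$. Each $i\in I$ lies in only finitely many of the sets $I(x_l)$. So there is an index $\bk$, with all entries at least $m$, such that for every $l$ the function $w^l_\bk$ is convex on $B_l$, the positivity statement of Proposition \ref{prop:almost} holds there, and $|w^l_\bk|\le t_lc_l$ on $B_l$. Put
\[
G_l=\max\bigl(G,\ h_l+w^l_\bk/t_l\bigr)\ \text{ on }B_l,\qquad G_l=G\ \text{ outside }B_l .
\]
By \eqref{eq:cap}, $G_l$ is a convex $\PL$ potential which equals $h_l+w^l_\bk/t_l$ on $V_l'$, and $|G_l-g|\le1$. Then
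\[
\Phi_m=\frac1m\,G+\sum_lt_l\,(G_l-G)
\]
is a convex global section of $\PL/H$ with $|\Phi_m-g/m|\le1/m$. On $V'_l$, the function $\Phi_m-w^l_\bk$ is convex, so $(d'd''\Phi_m)^q-(d'd''w_\bk^l)^q\succeq0$.

Put $s_m=s_\bk+\Phi_m^{\otimes q}$. By Proposition \ref{prop:almost}, we have $\theta(s_m)\succeq0$ on every $V_l'$, and $\theta(s_\bk)\to T$ as $m\to\infty$. Finally $(d'd''\Phi_m)^q\to0$, because the local representatives of $\Phi_m$ tend to $0$ uniformly.
\end{proof}

\section{Open subsets and abelian varieties}\label{s:open}

\subsection{Regularization on open subsets}
Convolution shrinks the domain of a current. We therefore let the radius of convolution vary, and we compensate for the resulting loss of positivity.

\begin{prop}\label{prop:reg}
Every closed strongly positive current $T$ on an open set $U\subset\R^n$ is a weak limit of smooth closed strongly positive forms on $U$.
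\end{prop}

\begin{proof}
Let $(\chi_j)$ be a locally finite partition of unity on $U$ with compact supports $L_j$. Choose a locally finite family of relatively compact open sets $U_j\supset L_j$ in $U$. Choose $r_j>0$ such that
\[
D_j=\{(x,y)\mid y\in L_j,\ |x-y|_\infty\le r_j\}\subset U_j\times U_j .
\]
We also write $\beta$ for the standard form on $\R^n\times\R^n$, and $\pi_1,\pi_2$ for the two projections.

Let $m$ be a smooth convex function on $\R$ which equals $\max(t,0)$ for $|t|\ge1$. For a smooth function $\delta\colon U\to(0,1]$, put
\[
m_i(x,y)=\delta(y)\,m\bigl((x_i-y_i)/\delta(y)\bigr),\qquad\Delta=d'd''m_1\wedge\dots\wedge d'd''m_n .
\]
The form $\Delta$ is supported where $|x-y|_\infty\le\delta(y)$. The function $\delta\,m(t/\delta)$ is convex in $(t,\delta)$, and its derivative in $\delta$ is bounded. Hence $d'd''m_i\ge-C|\Hess\delta(y)|\,\beta$.

Let numbers $\eta_j\in(0,1]$ be given. We take $\delta=\sum\delta_j\chi_j$, with constants $\delta_j>0$ so small that $\delta\le r_j$ and $d'd''m_i\ge-\eta_j\beta$ over $L_j$. We can take any given finite number of the $\delta_j$ to be equal and arbitrarily small. The form
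\[
T_\delta=\pi_{2*}(\pi_1^*T\wedge\Delta)
\]
is smooth and closed on $U$. Where $\delta$ is constant, it is the convolution of $T$ with $\prod_i\delta^{-1}m''(t_i/\delta)$. So we can make $T_\delta$ arbitrarily close to $T$, whatever the $\eta_j$ are. Write each factor of $\Delta$ as $(d'd''m_i+\eta_j\beta)-\eta_j\beta$ and expand. On $L_j$, this gives
\begin{equation}\label{eq:loss}
T_\delta\ge-2^n\eta_j\,\Omega_j,\qquad\Omega_j:=\pi_{2*}\Bigl(1_{D_j}\,\pi_1^*T\wedge\bigwedge_i(d'd''m_i+2\beta)\Bigr)\ge0 .
\end{equation}

We now dominate $\Omega_j$ by a closed form whose mass does not depend on $\delta$. Fix a smooth function $h_j$ which is at most $-2$ near $D_j$ and equals $|x-y|^2+4$ outside a compact set $F_j\subset U_j\times U_j$. Let $\tilde m_i$ be a regularized maximum of $m_i$ and $h_j$ which is the true maximum where they differ by at least $1$ \cite[I.5.18]{Dem}. Then $\tilde m_i=m_i$ near $D_j$ and $\tilde m_i=h_j$ outside $F_j$. There is a constant $C_j\ge2$, independent of $\delta$, such that the forms
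\[
\Delta_j'=\bigwedge_i(d'd''\tilde m_i+C_j\beta),\qquad\Delta_j''=(d'd''h_j+C_j\beta)^n
\]
have strongly positive factors. Their difference is closed and supported in $F_j$. So
\[
R_j=\pi_{2*}\bigl(\pi_1^*T\wedge(\Delta'_j-\Delta''_j)\bigr)
\]
is smooth and closed, with compact support in $U_j$. The form $\pi_{2*}(1_{F_j}\pi_1^*T\wedge\Delta_j'')$ is bounded and does not depend on $\delta$, so it is at most $C_j'\beta^q$ for some constant $C_j'$. Therefore
\[
\Theta_j:=R_j+C'_j\beta^q\ge\Omega_j .
\]
Since $p\ge1$, Stokes' theorem gives $\int R_j\wedge\beta^p=0$. For compact $L\subset U$, it follows that
\[
\int_L\Theta_j\wedge\beta^p\le C'_j\int_{L\cup U_j}\beta^n .
\]

Given $\varepsilon>0$, choose the $\eta_j$ with $\sum\eta_jC_j'(1+\operatorname{vol}U_j)<\varepsilon$, and then choose $\delta$. The form $T_\delta+2^n\sum\eta_j\Theta_j$ is smooth and closed, and it is strongly positive by \eqref{eq:loss}. The second summand has mass $O(\varepsilon)$ on each compact set. This proves the proposition.
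\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} for open subsets of $N_\R$]
A weak limit of effective cycles is closed and strongly positive. For the converse, we may assume by Proposition \ref{prop:reg} that the current is smooth. The function $|x|^2/2$ is a polarization. The map $\R\otimes\Lambda_\Q^qH\to\Lambda^qH_\R$ is a split surjection of constant sheaves, so every closed section of $W^q$ is admissible. Now apply Theorem \ref{thm:smooth}.
\end{proof}

\subsection{Tropical abelian varieties}\label{ss:abelian}
Let $X=N_\R/\Pi$ and $Q$ be as in the introduction. Then $g(x)=Q(x,x)/2$ is a polarization. The class $\{T\}\in H^{q,q}(X)$ of a closed current is the constant form obtained by averaging over all translations. The rational classes are the elements of $\Lambda^q\Pi^*_\Q\otimes\Lambda^qM_\Q$, and the eigenwave acts as $\sN$ up to sign (compare \cite{MZ,Zha}). By Lemma \ref{lem:linalg}(i), we have
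\[
\Hdg^q(X)=\bigl(\Lambda^q\Pi^*_\Q\otimes\Lambda^qM_\Q\bigr)\cap W^q .
\]

\begin{lem}\label{lem:hodge}
A smooth closed section $T$ of $W^q$ with $\{T\}\in\Hdg^q(X)_\R$ is admissible.
\end{lem}

\begin{proof}
The compact group $X$ acts by translations on the finite-dimensional space $H^q(X,\Lambda^qH_\R)$. The local system $\Lambda^qH_\R$ is an extension of $\Lambda^qM_\R$ by $\Lambda^{q-1}M_\R$, and the action on the cohomology of these two constant sheaves is trivial. So the action is unipotent, and hence trivial. Thus $\cl(T)=\cl(\{T\})$, and it suffices to treat a constant form $\gamma\in\Hdg^q(X)$.

Let $\omega_1,\dots,\omega_n$ be a basis of $\Pi$, with dual coordinates $t_1,\dots,t_n$. For $r\in\R$, let $\langle r\rangle\in H$ be the constant function with value $r$. The linear forms $m\in M_\Q$ and the constants $\langle m(\omega_i)\rangle$ span a local system $H_0\subset H$ of finite rank over $\Q$. The expression
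\[
\tilde m=1\otimes m-\sum_it_i\otimes\langle m(\omega_i)\rangle
\]
is invariant under $\Pi$, so it defines a smooth section of the flat bundle $\R\otimes H_0$ on $X$. Its image in $\bH$ is $d''m$, and $d\tilde m=-\sum_idt_i\otimes\langle m(\omega_i)\rangle$.

Write $\gamma=\sum\gamma_{IJ}\,dt_I\otimes m_J$ with $\gamma_{IJ}\in\Q$, where $(m_j)$ is a basis of $M$. Replacing each $m_j$ by $\tilde m_j$ lifts $\gamma$ to a form $\tilde\gamma$ with values in $\R\otimes\Lambda^q_\Q H_0$. Now write
\[
\sN\gamma=\sum r_{I'J'}\,dt_{I'}\otimes m_{J'} .
\]
The $r_{I'J'}$ are rational linear combinations of the numbers $m_j(\omega_i)$. The same computation, together with the $\Q$-linearity of $r\mapsto\langle r\rangle$, gives
\[
d\tilde\gamma=\pm\sum dt_{I'}\otimes\langle r_{I'J'}\rangle\wedge\tilde m_{J'} .
\]
Since $\sN\gamma=0$, the form $\tilde\gamma$ is closed. Its de Rham class maps to $\cl(\gamma)$.
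\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
A cycle with rational weights defines a class in $H_p(X,\Lambda^pN_\Q)$, so its class in $H^{q,q}(X)$ is rational by Poincar\'e duality. This class lies in $W^q$, because the current has values in $W^q$. The balancing conditions are rational linear equations in the weights. Hence every cycle is a real combination of cycles with rational weights, and its class lies in $\Hdg^q(X)_\R$. The three conditions of the theorem are preserved by weak limits, so they are necessary.

Conversely, convolution approximates $T$ by smooth closed strongly positive forms in the same class. These are admissible by Lemma \ref{lem:hodge}, and Theorem \ref{thm:smooth} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
The class of an effective cycle lies in $W^q_+\cap\Hdg^q(X)_\R$. Theorem \ref{thmB}, applied to constant forms, shows that these classes are dense in this cone. They form a convex cone, so they fill its interior in $\Hdg^q(X)_\R$. The interior is not empty, since it contains $\theta(g)^q$.

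If an effective cycle has a rational class, then its weights are a positive solution of a rational linear system, namely the balancing conditions and the equations prescribing the class. This system also has a positive rational solution.
\end{proof}

\section{Toric varieties}\label{s:toric}

To obtain convergence on $N_\Sigma$, we need finite cycles on $N_\R$, and we must prevent mass from escaping to the boundary. For both purposes, we first make the current conical at infinity and then apply Theorem \ref{thm:smooth} on the sphere.

\subsection{Currents of finite degree}
For a closed current $T\ge0$ on $\R^n$ and a convex function $\psi$, put
\[
\deg_\psi T=\int_{\R^n}T\wedge(d'd''\psi)^p\in[0,\infty].
\]
We recall the usual comparison principle.

\begin{lem}\label{lem:comp}
Let $\varphi$ and $\psi$ be convex, with $\psi\to\infty$ at infinity and $\varphi\le c\psi+C$ for some $c>0$. Then $\deg_\varphi T\le c^p\deg_\psi T$.
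\end{lem}

\begin{proof}
Let $c'>c$. For large $C'$, the function $\vartheta=\max(\varphi+C',c'\psi)$ equals $\varphi+C'$ on any given ball. It equals $c'\psi$ outside a compact set, so $\deg_\vartheta T=(c')^p\deg_\psi T$ by Stokes' theorem. Let the ball grow and let $c'\to c$.
\end{proof}

Fix a finite set of linear forms $\ell$ spanning $M_\R$. Put $\varphi=\sum_\ell\sqrt{1+\ell^2}$ and $\deg=\deg_\varphi$.

\begin{prop}\label{prop:degree}
Let $T\ge0$ be a closed current on $\R^n$ with $\deg T<\infty$. Then there are tropical cycles $Z_m\succeq0$ with finitely many cells such that $Z_m\to T$ weakly and $\deg Z_m\to\deg T$.
\end{prop}

\begin{proof}
Call $T$ \emph{approximable} if the conclusion holds. The degree is lower semicontinuous. So if $T_k\to T$ with $T_k$ approximable and $\limsup\deg T_k\le\deg T$, then $T$ is approximable.

For $R>0$, let $T^R$ be $R^{-q}$ times the pull-back of $T$ under $x\mapsto Rx$. The measure $T^R\wedge(d'd''\psi)^p$ is the image of $T\wedge(d'd''(R\psi(\cdot/R)))^p$ under $x\mapsto x/R$. Since $R\varphi(\cdot/R)-\varphi$ is bounded, Lemma \ref{lem:comp} gives $\deg T^R=\deg T$. In particular, $T^R$ is approximable if $T$ is.

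\emph{Step 1: smoothing.} Let $T_0$ be the convolution of $T$ with a smooth probability density supported near $0$. Let $T_1=\int A^*T_0\,d\varrho(A)$, where $\varrho$ is a smooth probability measure on $\GL_n(\R)$ supported near the identity. As the supports shrink, $T_1\to T$, and $\limsup\deg T_1\le\deg T$ by Lemma \ref{lem:comp}. So it suffices to show that $T_1$ is approximable.

The currents $T_0^R$ have constant degree. Hence they converge to a closed current $T_\infty\ge0$ along some sequence $R\to\infty$, to which we restrict. Put $C=\int A^*T_\infty\,d\varrho(A)$. Then $T_1^R\to C$ weakly on $\R^n$, and $\deg C\le\deg T_1$. Since $\GL_n(\R)$ acts transitively on $\R^n\setminus\{0\}$, the current $C$ is smooth there, and $T_1^R\to C$ in the $C^\infty$-topology there.

The measure $T_0\wedge(d'd''|x|)^p$ is finite by Lemma \ref{lem:comp}, and $|x|$ is homogeneous. Therefore $T_\infty\wedge(d'd''|x|)^p=0$ away from the origin. For $x\ne0$, a non-zero product $[v_1]\wedge\dots\wedge[v_q]$ is annihilated by $(d'd''|x|)^p$ only if all the $v_k$ vanish at $x$. So away from the origin, $T_\infty$ has values in $\Lambda^qx^\perp\otimes\Lambda^qx^\perp$, and the same holds for $C$.

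This has two consequences for $C$, seen as an element of $\bA^{q,q}$. It takes values in $\Lambda^qM_\R\subset\Lambda^qH_\R$, and its contraction with the Euler vector field vanishes. As $C$ is closed, Cartan's formula shows that it is the pull-back of a $\Lambda^qM_\R$-valued form on $S^{n-1}$ under $x\mapsto x/|x|$.

\emph{Step 2: gluing.} Let $\Omega=\{1/2<|x|<3\}$. The forms $T_1^R$ are $d$-exact, since they are closed on $\R^n$. The exact forms are a closed subspace of $\bA^{q,q}(\Omega)$, so $C|_\Omega$ is exact too. By the open mapping theorem, $T^R_1-C=d\sigma_R$ on $\Omega$ with $\sigma_R\to0$ in the $C^\infty$-topology. By Lemma \ref{lem:exact}, we get $T_1^R-C=d'd''S_R$ for sections $S_R\to0$ of $W^{q-1}$.

Let $0\le\chi\le1$ be smooth, equal to $1$ near $\{|x|\le1\}$ and to $0$ near $\{|x|\ge2\}$. Let $T'_R$ be the smooth closed form which equals $T_1^R$ on $\{|x|<1\}$, $C+d'd''(\chi S_R)$ on $\Omega$, and $C$ on $\{|x|>2\}$. It differs from $\chi T_1^R+(1-\chi)C\ge0$ by a section of $W^q$ which is supported in $\{1\le|x|\le2\}$ and tends to $0$ uniformly. So for fixed $\varepsilon>0$ and large $R$, we have
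\[
T''_R:=T'_R+\varepsilon\bigl(d'd''\sqrt{1+|x|^2}\bigr)^q\ge0 .
\]
The currents $T_R'-C$ are supported in a fixed ball and tend to $0$ weakly. Hence $\limsup_R\deg T''_R\le\deg T_1+O(\varepsilon)$. On the ball of radius $R$, we have
\[
(T''_R)^{1/R}=T_1+\varepsilon\bigl(d'd''\sqrt{R^2+|x|^2}\bigr)^q,
\]
and this tends to $T_1$ as $R\to\infty$. It therefore suffices to show that $T''_R$ is approximable.

\emph{Step 3: passing to the sphere.} Identify $\R^n$ with the chart $\{x_0>0\}$ of the sphere $S^n$ with coordinates $(x_0,x)$. The function $\sqrt{1+|x|^2}$ is the expression in this chart of the constant function $1$, which is a polarization of $S^n$. By Step 1, the form $T'_R$ is, near the equator, a pull-back under $(x_0,x)\mapsto x/|x|$ with values in $\Lambda^qM_\R$. So both summands of $T_R''$ extend smoothly across the equator, and these extensions are invariant under $x_0\mapsto-x_0$. By reflection, $T''_R$ extends to a smooth closed strongly positive form on $S^n$. It is admissible because $H^q(S^n,\R)=0$.

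Let $s_m$ be the symbols given by Theorem \ref{thm:smooth}, and let $Z_m=\theta(s_m)$ in the chart $\{x_0>0\}$. Then $Z_m\succeq0$ and $Z_m\to T''_R$. Since $S^n$ is compact, each $Z_m$ has finitely many cells.

It remains to check the degrees. Let $f_1,\dots,f_n$ be smooth functions on an open subset of $S^n$. Their mixed Monge--Amp\`ere measure in the chart $\{h_0>0\}$ is the top-degree form $h_0\wedge\theta(f_1)\wedge\dots\wedge\theta(f_n)$, with values in $\Lambda^{n+1}H_\R\cong\R$. At each point, this form depends on $h_0\in H_\R$ only through the value of $h_0$ there. So the measure divided by the function $h_0$ does not depend on the chart. By approximation, the same holds for differences of convex functions.

The function $\varphi$ is the expression of the convex function $\hat\varphi=\sum_\ell\sqrt{x_0^2+\ell^2}$ on $S^n$. Thus the measures $h_0^{-1}\,\theta(s_m)\wedge(d'd''(\hat\varphi/h_0))^p$ glue to a measure $\nu_m$ on $S^n$. By the continuity of products, $\nu_m$ converges weakly to the analogous measure $\nu$ for $T''_R$. Hence
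\[
\deg Z_m=\int_{S^n}\max(x_0,0)\,d\nu_m\longrightarrow\int_{S^n}\max(x_0,0)\,d\nu=\deg T''_R.\qedhere
\]
\end{proof}

\subsection{Approximation on tropical and complex toric varieties}
Let $\Sigma$ be a smooth projective fan. An effective tropical cycle of dimension $p$ on $N_\Sigma$ is a finite sum of effective cycles of dimension $p$, each of which has finitely many cells and lies in some stratum $N(\sigma)$.

Such a cycle defines a closed strongly positive current on $N_\Sigma$. Indeed, if a $p$-dimensional cell accumulates at a point of a smaller stratum, then the projection to that stratum is not injective on the cell. So the restriction to the cell of any form of bidegree $(p,b)$ or $(b,p)$ has compact support, and Stokes' theorem applies.

Choose a polytope with normal fan $\Sigma$ which contains $0$ in its interior. Let $\psi$ be a regularized maximum of the linear functions on $N_\R$ which define its convex support function. Then $\psi$ is convex, it grows linearly, and $d'd''\psi$ extends to a Lagerberg form on $N_\Sigma$.

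\begin{proof}[Proof of Theorem \ref{thmA} for $N_\Sigma$]
Necessity is clear. Let $T$ be closed and strongly positive. We use the canonical decomposition from \cite[Theorem 6.1.6, Proposition 6.1.8 and Corollary 7.2.5]{BGJK}. It states that $T=\sum_\sigma T_\sigma$, where $T_\sigma$ is the direct image of a closed positive current on the closure of $N(\sigma)$ for which the complement of $N(\sigma)$ is a null set.

The current $T_\sigma$ is strongly positive on $N(\sigma)$. To see this, pull back a weakly positive test form from $N(\sigma)$, multiply it by cut-off functions decreasing to the characteristic function of $N(\sigma)$, apply $T$, and use dominated convergence. The closure of $N(\sigma)$ is again the tropicalization of a smooth projective toric variety. So we may assume that $T=T_{\{0\}}$. This means that $T(\alpha)=\int_{N_\R}T\wedge\alpha$ for all $\alpha\in A^{p,p}(N_\Sigma)$.

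In the definition of $\varphi$, let $\ell$ run through the toric coordinates of all maximal cones of $\Sigma$. We have $\deg_\psi T=T((d'd''\psi)^p)<\infty$, so $\deg T<\infty$ by Lemma \ref{lem:comp}. Let $Z_m$ be as in Proposition \ref{prop:degree}. The measures $Z_m\wedge(d'd''\varphi)^p$ converge weakly on $N_\R$ to $T\wedge(d'd''\varphi)^p$, and their total masses converge as well. Therefore their mass outside a large compact subset of $N_\R$ is uniformly small.

Let $\alpha\in A^{p,p}(N_\Sigma)$. Near a point of $N_\Sigma$, let $u_j$, $j\in J$, be those toric coordinates of a suitable maximal cone which are finite at this point. There, $\alpha$ involves only the $d'u_j$ and $d''u_j$ with $j\in J$, with bounded coefficients, and $d'd''\varphi\ge c\sum_{j\in J}[u_j]$ for some $c>0$. Since $N_\Sigma$ is compact, there is a constant $C_\alpha$ with
\[
|S\wedge\alpha|\le C_\alpha\,S\wedge(d'd''\varphi)^p
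\]
for all currents $S\ge0$ of bidegree $(q,q)$ on $N_\R$. Together with the uniform bound at infinity, this gives $Z_m(\alpha)\to T(\alpha)$.
\end{proof}

By \cite[Theorem B]{BGJK}, an effective cycle $Z$ on $N_\Sigma$ is the image under $\trop_*$ of a unique closed positive current $\mathcal T_Z$ which is invariant under $\mathbb S$ and $F$. We call $\mathcal T_Z$ the \emph{complex tropical current} of $Z$. For a cycle in $N_\R$, it is the extension by zero of the current of Babaee and Huh \cite[Example 7.1.7 and Proposition 6.1.10]{BGJK}.

\begin{proof}[Proof of Corollary \ref{corD}]
The stated conditions hold for each $\mathcal T_Z$ and pass to weak limits. Conversely, suppose that $S$ satisfies them. By Theorem \ref{thmA}, there are effective cycles $Z_m\to\trop_*S$. The closed form $\trop^*(d'd''\psi)$ represents a K\"ahler class on $X^{\rm an}_\Sigma$. So the mass of $\mathcal T_{Z_m}$ with respect to a K\"ahler form in this class is $Z_m((d'd''\psi)^p)$, which is bounded. Every cluster point of the sequence $(\mathcal T_{Z_m})$ is closed, positive and invariant, and its image is $\trop_*S$. By the injectivity in \cite[Theorem B]{BGJK}, it equals $S$. Hence $\mathcal T_{Z_m}\to S$.
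\end{proof}

\end{document}
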